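\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}
\def\NN{{\mathbb N}}
\def\RR{{\mathbb R}}
\def\one{{\mathbf 1}}

\def\Stdepth{\operatorname{Stdepth}}
\def\Hdepth{\operatorname{Hdepth}}
\def\depth{\operatorname{depth}}
\def\Tor{\operatorname{Tor}}
\def\supp{\operatorname{supp}}

\def\cE{{\mathcal E}}
\def\cV{{\mathcal V}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{remarks}[lemma]{Remarks}

\title{Cohen--Macaulay rings of Stanley depth one}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Stanley's conjecture predicted that depth is a lower bound for the
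Stanley depth of a multigraded module over a polynomial ring $R$.
Duval, Goeckner, Klivans and Martin refuted it by an example in which
the two invariants differ by one. We show that no unbounded function
of the depth is a lower bound. For every $d\ge1$ we construct a
monomial ideal $I$ in $22d$ indeterminates such that $R/I$ is
Cohen--Macaulay of dimension $d$ and has Stanley depth $1$, the
smallest value compatible with positive depth. This allows us to
determine all pairs of integers that occur as depth and Stanley depth
of a ring $R/I$. We also construct monomial ideals $J$ of Stanley
depth at most $22$ for which both the depth and the Stanley depth of
$R/J$ are arbitrarily large. The examples are explicit and independent
of the field, and the upper bounds hold for Hilbert depth as well.
\end{abstract}

\maketitle

\section{Introduction}

Let $R=K[X_1,\dots,X_n]$ be a polynomial ring over a field, and let
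$M$ be a finitely generated $\ZZ^n$-graded $R$-module. A \emph{Stanley
decomposition} writes the vector space $M$ as a finite direct sum of
free modules $K[Z]x$, with $x$ homogeneous and $Z$ a set of
indeterminates. The \emph{Stanley depth} $\Stdepth M$ is the largest
$s$ for which this can be done with $|Z|\ge s$ in all summands.
Stanley \cite{S} conjectured in 1982 that
\begin{equation}\label{Stconj}
\Stdepth M\ge\depth M.
\end{equation}
(Our reference for commutative algebra is \cite{BH}. The work on the
conjecture up to 2013 is surveyed in \cite{H}.)

Two general results support this inequality. Its analogue for the
standard $\ZZ$-grading over an infinite field is a theorem of
Baclawski and Garsia \cite{BG}. In the multigraded case, Bruns,
Krattenthaler and Uliczka \cite{BKU} proved the implication
\begin{equation}\label{first}
\depth M\ge1\quad\Longrightarrow\quad\Stdepth M\ge1,
\end{equation}
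which had been stated by Cimpoea\c{s} \cite{C}. They also introduced
the \emph{Hilbert depth}, an upper bound for Stanley depth that is
computed from the Hilbert series alone, and asked whether at least
this larger invariant is bounded below by the depth.

Duval, Goeckner, Klivans and Martin \cite{DGKM} answered both
questions negatively with a Stanley--Reisner ring of depth $4$ and
Stanley depth $3$; a balanced counterexample followed in \cite{JV}.
In the published counterexamples known to us the two invariants differ
by one, and so it is natural to look for a corrected inequality.
Katth\"an \cite{K} proposed a conjecture which implies
$\Stdepth R/I\ge\depth R/I-1$ and $\Stdepth I\ge\depth I$ for monomial
ideals $I$. A related question, going back to Herzog and others,
is whether $\Stdepth I\ge\Stdepth R/I$; see \cite{H,KY}. The least one
would expect of any corrected form of \eqref{Stconj} is that the
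Stanley depth tends to infinity with the depth.

In this paper we show that even this fails, and that \eqref{first} is
the only lower bound that depth provides. For every $d\ge1$ there is a
monomial ideal $I$ in $22d$ indeterminates with
$$
\dim R/I=\depth R/I=d\qquad\text{and}\qquad\Stdepth R/I=1
$$
(Theorem~\ref{main}). It follows that depth and Stanley depth of a
ring $R/I$ vanish simultaneously, and are otherwise unrelated
(Corollary~\ref{pairs}). Restricting attention to ideals does not
help. In the same number of indeterminates we find a monomial ideal
$J$ with
$$
\depth R/J\ge d,\qquad\Stdepth R/J\ge d,\qquad\text{and}\qquad
\Stdepth J\le22
$$
(Theorem~\ref{ideal}). Thus none of the inequalities above can be
repaired by applying an unbounded increasing function to its
right-hand side. The value $1$ in the first theorem is best possible,
whereas we do not know the best constant in the second.

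Both families come from one finite set. In Section~\ref{Blocks} we
divide the indeterminates into $m$ blocks of size $d$ and attach a
module to every convex subset $U$ of the poset $\{0,1,2\}^m$. Call a
subset a cylinder if it is a union of parallel lines. When $U$ can be
built from cylinders by adding \emph{and subtracting} them, the module
has depth at least $d$. A Hilbert decomposition, in contrast, can only
add. If its depth is at least $2$, it yields an approximate tiling of
$U$, with nonnegative weights, by lines and by orthants of dimension
at least $2$. Neither property of $U$ involves $d$, and therefore a
single set that has the first but not the second serves for all $d$.
We construct such a set for $m=22$ in Section~\ref{Example}. The
obstruction to a tiling is that a certain graph has $84$ edges and
only $80$ vertices. The consequences are drawn in
Section~\ref{Compare}.

\section{Block gradings and Hilbert depth}\label{Blocks}

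Throughout, $K$ is an arbitrary field, and modules over a polynomial
ring $R$ in $n$ indeterminates are finitely generated and
$\ZZ^n$-graded. The zero module has depth $\infty$. Unit vectors are
denoted by $e_i$, and $\NN$ includes $0$.

\begin{definition}
A \emph{Stanley decomposition} of $M$ is a finite decomposition
$$
M=\bigoplus_\nu K[Z_\nu]x_\nu
$$
of graded vector spaces, where $x_\nu$ is homogeneous, $Z_\nu$ is a
set of indeterminates, and $K[Z_\nu]x_\nu$ is free of rank one over
$K[Z_\nu]$. Its depth is $\min_\nu|Z_\nu|$, and $\Stdepth M$ is the
largest depth of such a decomposition.
\end{definition}

Stanley decompositions always exist (see \cite[Section~2]{BKU}). We
shall need the following known facts.

\begin{proposition}\label{known}
Let $I$ be a proper monomial ideal of $R$.
\begin{enumerate}
\item If $\depth M\ge1$, then $\Stdepth M\ge1$.
\item If $\depth R/I=0$, then $\Stdepth R/I=0$.
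\item Adjoining an indeterminate to $R$ increases both $\depth R/I$
and $\Stdepth R/I$ by $1$.
\item The ideal generated by all $n$ indeterminates has Stanley depth
$\lceil n/2\rceil$.
\end{enumerate}
\end{proposition}

For (1) and (2) see \cite[Proposition~2.13 and Remark~2.14]{BKU} and
\cite{C}. Part (3) is \cite[Lemma~3.6]{HVZ}, and (4) is the theorem of
Bir\'o et al.\ \cite{BHKTY}.

Now let $m$ and $d$ be positive integers, $n=md$, and
$$
R=K[X_{ij}:1\le i\le m,\ 1\le j\le d].
$$
The indeterminates $X_{i1},\dots,X_{id}$ form the $i$-th
\emph{block}, and the \emph{block grading} is the $\ZZ^m$-grading with
$\deg X_{ij}=e_i$. It lies between the two gradings studied in
\cite{BKU}, and the definition of Hilbert depth given there carries
over.

\begin{definition}
A \emph{Hilbert decomposition} of $M$ in the block grading is a
representation of its $\ZZ^m$-graded Hilbert series as a finite sum of
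series
\begin{equation}\label{term}
\frac{T_1^{c_1}\cdots T_m^{c_m}}{(1-T_1)^{k_1}\cdots(1-T_m)^{k_m}},
\qquad c_i\in\ZZ,\quad 0\le k_i\le d.
\end{equation}
Its depth is the smallest value of $k_1+\dots+k_m$ among the summands.
The \emph{Hilbert depth} $\Hdepth_mM$ is the largest depth of such a
decomposition.
\end{definition}

The multigraded Hilbert depth $\Hdepth_nM$ is the special case in
which each indeterminate is regarded as a block of its own. Passing to
Hilbert series and then coarsening the grading, we obtain
\begin{equation}\label{chain}
\Stdepth M\le\Hdepth_nM\le\Hdepth_mM.
\end{equation}

Our modules are described by subsets of
$$
\Omega_m=\{0,1,2\}^m,
$$
ordered componentwise. An \emph{order ideal} of a poset is a subset
closed downwards, and a \emph{filter} is a subset closed upwards. A
set $U\subset\Omega_m$ is \emph{convex} if $p\le q\le r$ and
$p,r\in U$ imply $q\in U$. Equivalently, $U=U_1\setminus U_2$ with
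filters $U_2\subset U_1$.

\begin{definition}\label{defM}
Fix an integer $L\ge0$. The \emph{type} of a monomial of block degree
$a\in\NN^m$ is the point of $\Omega_m$ whose $i$-th coordinate is
$$
0\ \text{ if }a_i\le L,\qquad 1\ \text{ if }a_i=L+1,\qquad
2\ \text{ if }a_i\ge L+2.
$$
For a convex set $U$, the module $M(U)$ has as a $K$-basis the
monomials whose type lies in $U$. The product of an indeterminate and
a basis element is the usual one if its type lies in $U$, and is $0$
otherwise.
\end{definition}

If $U$ is a filter, then $M(U)$ is a monomial ideal. In general
$M(U)=M(U_1)/M(U_2)$, and in particular $M(U)$ has the form $R/I$ if
$U$ is an order ideal of $\Omega_m$. If $V$ is an order ideal of the
convex set $U$, then $V$ and $U\setminus V$ are convex, and we have an
exact sequence
\begin{equation}\label{exact}
0\to M(U\setminus V)\to M(U)\to M(V)\to0.
\end{equation}

\begin{remark}
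The ideals $M(U)$ arise from monomial ideals in $m$ indeterminates by
replacing the $i$-th indeterminate with the ideal
$(X_{i1},\dots,X_{id})$. This is the \emph{expansion} of Bayati and
Herzog \cite{BaH}. What matters for us is to combine it with an offset
$L$ that is large compared to $d$.
\end{remark}

A \emph{line in direction $i$} consists of three points of $\Omega_m$
that agree outside the $i$-th coordinate. A \emph{cylinder in
direction $i$} is a union, possibly empty, of such lines.

\begin{definition}\label{defadm}
The \emph{admissible} sets form the smallest class of convex subsets
of $\Omega_m$ with the following properties:
\begin{enumerate}
\item it contains all convex cylinders;
\item if $V$ is an order ideal of a convex set $U$, and two of the
sets $U$, $V$, $U\setminus V$ belong to the class, then so does the
third.
\end{enumerate}
\end{definition}

Admissibility is preserved by permutations of the coordinates, by the
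reflection
$$
p\mapsto p^*=(2-p_1,\dots,2-p_m),
$$
and by the passage from $U$ to $U\times B$, where
$B\subset\Omega_{m'}$ is any convex set. Indeed, each of these
operations takes convex cylinders to convex cylinders, and triples as
in (2) to such triples. (The reflection interchanges the roles of $V$
and $U\setminus V$.)

\begin{proposition}\label{deep}
If $U$ is admissible, then $\depth M(U)\ge d$ for every $L$.
\end{proposition}

\begin{proof}
We claim that $\Tor_j^R(M(U),K)_b=0$ for all $j$ and all $b\in\NN^n$
whose support meets every block. If $U$ is a convex cylinder in
direction $i$, then $M(U)=M'\otimes_KK[X_{i1},\dots,X_{id}]$ with a
module $M'$ over the ring generated by the other blocks. The shifts in
the minimal free resolution of $M(U)$ then vanish on the $i$-th block,
and the claim holds. By the long exact sequence of $\Tor$, the claim
for two of the modules in \eqref{exact} implies it for the third.
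Hence it holds for all admissible sets.

Now compute $\Tor$ as Koszul homology. Since $M(U)$ lives in degrees
belonging to $\NN^n$, so does its Koszul complex, and the part of
degree $b$ vanishes in homological degrees $j>|\supp b|$. By the
claim, only degrees with $|\supp b|\le n-d$ contribute to the
homology. Therefore $M(U)$ has projective dimension at most $n-d$, and
the Auslander--Buchsbaum formula applies.
\end{proof}

We turn to Hilbert depth. For $c\in\Omega_m$ and
$Z\subset\{1,\dots,m\}$, the set
$$
\{p\in\Omega_m:\ p_i\ge c_i\text{ for }i\in Z,\ \
p_i=c_i\text{ for }i\notin Z\}
$$
is an \emph{orthant}, and the elements of $Z$ are its
\emph{directions}. An \emph{$s$-tile} is a line, or an orthant with at
least $s$ directions. For $s>m$ the only $s$-tiles are the lines. The
indicator function of a set $Q$ is denoted by $\one_Q$.

Orthants correspond to the intervals in the description of Stanley
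depth by Herzog, Vladoiu and Zheng \cite{HVZ}. The point of the next
proposition is that, for large $L$, all summands \eqref{term} that
involve a block more than once can be replaced by lines, with a small
total error.

\begin{proposition}\label{approx}
Let $N\ge25m$ be an integer, and let $L=Nd$. Suppose that $U$ is
convex and $\Hdepth_mM(U)\ge s$. Then there is a nonnegative linear
combination $g$ of indicator functions of $s$-tiles contained in $U$
such that
$$
|g(p)-\one_U(p)|\le\frac{6m}N\qquad\text{for all }p\in\Omega_m.
$$
\end{proposition}

\begin{proof}
Let $h=\binom{L+d-1}{d-1}^m$, and set
$$
H(p)=h^{-1}\dim_KM(U)_{(L+p_1,\dots,L+p_m)},\qquad p\in\NN^m.
$$
The number of all monomials of this block degree, divided by $h$, is
$$
\prod_{i=1}^m\prod_{j=1}^{d-1}\Bigl(1+\frac{p_i}{L+j}\Bigr).
$$
Consequently
\begin{equation}\label{growth}
H(p)\le\exp\bigl((p_1+\dots+p_m)/N\bigr)\qquad\text{for }p\in\NN^m.
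\end{equation}
Moreover, $H$ vanishes on $\Omega_m\setminus U$, and
\begin{equation}\label{flat}
1\le H(p)\le\exp(2m/N)\le1+6m/N\qquad\text{for }p\in U.
\end{equation}

For $t\in\ZZ$ let $\varphi_k(t)$ be the coefficient of $T^t$ in
$(1-T)^{-k}$. A Hilbert decomposition of depth at least $s$ gives
$H=\sum_\nu f_\nu$, where each summand has the form
$$
f_\nu(p)=h^{-1}\prod_{i=1}^m\varphi_{k_i}(L+p_i-c_i),\qquad
k_1+\dots+k_m\ge s.
$$
We define functions $g_\nu$ on $\Omega_m$, distinguishing two cases.

Suppose first that all $k_i$ are at most $1$. Since $\varphi_0$ and
$\varphi_1$ are the indicator functions of $\{0\}$ and $\NN$, the
restriction of $hf_\nu$ to $\Omega_m$ is zero or the indicator
function of an orthant with at least $s$ directions. In this case let
$g_\nu=f_\nu$.

Otherwise choose an index $i=i(\nu)$ with $k_i\ge2$. Write $p[i,t]$
for the point obtained from $p$ by changing its $i$-th coordinate to
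$t$, and let $g_\nu(p)=f_\nu(p[i,0])$. This is a nonnegative
combination of indicator functions of lines in direction $i$. The
first and second backward differences of $\varphi_{k_i}$ are
$\varphi_{k_i-1}$ and $\varphi_{k_i-2}$, so $\varphi_{k_i}$ is
nondecreasing and convex on $\ZZ$. For $p\in\Omega_m$ it follows that
$$
0\le f_\nu(p)-g_\nu(p)
\le\frac{p_i}N\bigl(f_\nu(p[i,N])-f_\nu(p[i,0])\bigr)
\le\frac2Nf_\nu(p[i,N]).
$$

Let $g=\sum_\nu g_\nu$. We add these inequalities, grouping them
according to $i(\nu)$, and use \eqref{growth}:
$$
0\le H(p)-g(p)\le\frac2N\sum_{i=1}^mH(p[i,N])
\le\frac{2m}N\exp\Bigl(1+\frac{2m}N\Bigr)\le\frac{6m}N.
$$
The last step holds because $\exp(1.08)<3$. In particular $g$ vanishes
outside $U$, so all tiles with a positive coefficient lie in $U$. On
$U$ the desired estimate follows from \eqref{flat}.
\end{proof}

\section{An admissible set without tilings}\label{Example}

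In view of Propositions~\ref{deep} and \ref{approx}, we look for an
admissible order ideal whose indicator function cannot be approximated
by nonnegative combinations of $2$-tiles. We first describe the
obstruction.

Let $D$ be an order ideal of $\Omega_m$. For $r\in\{0,1\}^m$ and
$F\subset\{1,\dots,m\}$, let $r^F$ be the point obtained from $r$ by
raising the coordinates in $F$ to $2$. Then
$$
\Delta_r=\{F:r^F\in D\}
$$
is a simplicial complex. For a function $f:\Omega_m\to\RR$ we set
$$
\chi_r(f)=\sum_{F\in\Delta_r}(-1)^{|F|}f(r^F).
$$

\begin{definition}
A \emph{bar} of $D$ is a pair $(r,E)$ such that $r\in\{0,1\}^m$, the
complex $\Delta_r$ is a tree (a connected complex of dimension one
without cycles), and $E=\{i,j\}$ is an edge of $\Delta_r$. The point
$r^E$ is the \emph{top} of the bar, and $r^{\{i\}}$ and $r^{\{j\}}$
are its \emph{ends}.
\end{definition}

We shall see that, in a partition of $D$ into $2$-tiles, the tile
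covering the top of a bar would have to cover one of its ends, too.
The reason is a familiar one from the theory of partitionable
complexes: if the reduced Euler characteristic vanishes, then no facet
can form an interval by itself (compare \cite[Lemma~2.1]{W}). Hence
there would be at least as many ends as tops. The following
proposition expresses this argument as a linear inequality.

\begin{proposition}\label{count}
Let $\cE$ be a set of bars of $D$ with pairwise distinct tops, let
$\cV$ be the set of their ends, and define
$$
W(f)=\sum_{v\in\cV}f(v)+\sum_{(r,E)\in\cE}\bigl(\chi_r(f)-f(r^E)\bigr).
$$
Then the following hold:
\begin{enumerate}
\item $W(\one_D)=|\cV|-|\cE|$;
\item $|W(f)|\le(2m+3)\,|\cE|\,\max|f|$ for every function $f$;
\item $W(\one_Q)\ge0$ for every $2$-tile $Q\subset D$.
\end{enumerate}
\end{proposition}

\begin{proof}
A tree with $k$ vertices has $k-1$ edges and, counting the empty set,
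$2k$ faces. Thus $\chi_r(\one_D)=0$ and $|\chi_r(f)|\le2m\max|f|$ for
every bar $(r,E)$. Since $|\cV|\le2|\cE|$, this proves (1) and (2).

For (3), consider a bar $(r,E)$ and the subset
$$
Q_r=\{F:r^F\in Q\}
$$
of $\Delta_r$. Since $Q$ is a product of subsets of $\{0,1,2\}$, the
set $Q_r$ is empty or an interval of the Boolean lattice. Therefore
$\chi_r(\one_Q)=0$, unless $Q_r$ consists of a single face $F$. In the
latter case $Q$ is not a line, because a line in direction $i$ through
$r^F$ contains both $r^{F\cup\{i\}}$ and $r^{F\setminus\{i\}}$. So $Q$
is an orthant with a set $Z$ of at least two directions. As
$r^{F\cup Z}\in Q$, we have $Z\subset F$. Faces of a tree have at most
two elements, whence $|F|=2$. We have shown that
\begin{equation}\label{chi}
\chi_r(\one_Q)=\begin{cases}1&\text{if }|Q_r|=1,\\
0&\text{otherwise.}\end{cases}
\end{equation}

If $Q$ contains no top of a bar in $\cE$, then (3) follows. Suppose
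that $Q$ contains the top $r^E$ of $(r,E)\in\cE$. For each direction
$i$ of $Q$ we have $r^{E\cup\{i\}}\in Q\subset D$, and so $i\in E$.
Hence all points of $Q$ agree with $r$ outside $E$, and $r^E$ is the
only one that has two coordinates equal to $2$. Thus $Q$ contains
exactly one top, and the terms $-\one_Q(r^E)$ contribute $-1$ in
total. If $Q_r=\{E\}$, this is compensated by $\chi_r(\one_Q)=1$.
Otherwise the interval $Q_r$ contains a one-element subset of $E$, so
that $Q$ contains an end of $(r,E)$, and this end compensates for it.
\end{proof}

Now we construct the example. Its building block lives in $\Omega_7$.
Let $P$ be the path with edges $\{1,2\},\{2,3\},\dots,\{5,6\}$, viewed
as a simplicial complex, and set
$$
P_\ell=\bigl\{p\in\Omega_6:\{i:p_i\ge\ell\}\in P\bigr\},
\qquad\ell=1,2.
$$
These are order ideals with $P_1\subset P_2$. Let
$$
\alpha=e_3+e_5\qquad\text{and}\qquad\beta=e_2+e_4.
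$$
Writing $\langle\,\cdots\rangle$ for the order ideal generated by a
list of points, we define three order ideals of $\Omega_7$:
\begin{align*}
B&=\langle\alpha,\ \beta\rangle,\\
A&=\langle\alpha+2e_1,\ \beta+2e_6,\ 2e_1+2e_7,\ 2e_6+2e_7\rangle,\\
C&=\bigl(P_2\times\{0\}\bigr)\cup\bigl(P_1\times\{0,1,2\}\bigr).
\end{align*}
One has $B\subset A\subset C$.

We write the points of $\Omega_{22}$ as $(p,p',p'',t)$, with three
\emph{components} $p,p',p''\in\Omega_7$ and a last coordinate $t$.

\begin{definition}\label{defD}
Let $D\subset\Omega_{22}$ be the set of points $(p,p',p'',t)$ such
that two of the components lie in $B$, and the remaining one lies in
$C$ if $t=0$, and in $A$ if $t>0$.
\end{definition}

For the rest of the paper $D$ denotes this set. It is an order ideal,
being a union of products of order ideals.

\begin{lemma}\label{Dadm}
The order ideal $D$ is admissible.
\end{lemma}

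\begin{proof}
By Definition~\ref{defadm}, an order ideal is admissible if it can be
reached from the empty set through a chain of order ideals with
admissible differences.

For $k=1,\dots,6$, the points $p\in P_\ell$ with $p_j<\ell$ for all
$j>k$ form an order ideal. For $k=1$ it is a cylinder in direction
$1$. In passing from $k-1$ to $k$ we add the set
$$
\{p:\ p_k\ge\ell,\ \ p_j<\ell\text{ for }j\ne k-1,k\},
$$
a cylinder in direction $k-1$. Thus $P_1$ and $P_2$ are admissible,
and so is $P_2\setminus P_1$. The set $C$ arises from the order ideal
$P_1\times\{0,1,2\}$, a cylinder, by adding
$(P_2\setminus P_1)\times\{0\}$. Hence $C$ is admissible.

The order ideal $\langle2e_1+2e_7,\ 2e_6+2e_7\rangle$ is a cylinder in
direction $7$. We obtain $A$ from it by adding successively
$$
\{p\le\alpha+2e_1:(p_3,p_5)\ne(0,0)\}\quad\text{and}\quad
\{p\le\beta+2e_6:(p_2,p_4)\ne(0,0)\},
$$
which are cylinders in directions $1$ and $6$. So $A$ is admissible,
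and therefore $C\setminus A$ is admissible, too.

Finally, the points of $\Omega_{22}$ with two components in $B$ and
the remaining one in $A$ form an order ideal that is a cylinder in
direction $22$. We obtain $D$ from it by adding
$$
(C\setminus A)\times B\times B\times\{0\}
$$
and then the two sets that arise from this one by permuting the
components. These three sets are admissible and pairwise disjoint, and
each step produces an order ideal.
\end{proof}

\begin{lemma}\label{bars}
There are $84$ bars of $D$ that have pairwise distinct tops and
altogether at most $80$ ends.
\end{lemma}

\begin{proof}
We connect $\alpha$ to $\beta$ by the following points of
$\{0,1\}^7$:
\begin{align*}
r_1&=(0,0,1,0,1,0,0)=\alpha,\\
r_2&=(0,1,1,0,1,0,0),\\
r_3&=(0,1,0,0,1,0,0),\\
r_4&=(0,1,0,1,1,0,0),\\
r_5&=(0,1,0,1,0,0,0)=\beta.
\end{align*}
Since $r_{k-1}$ and $r_k$ differ only in the $k$-th coordinate,
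\begin{equation}\label{glue}
r_{k-1}^{\{k\}}=r_k^{\{k\}},\qquad k=2,\dots,5.
\end{equation}

\smallskip
{\sc Step 1}. Let $F\subset\{1,\dots,7\}$. None of the $r_k$ has a
face of $P$ as its support, so $r_k^F\notin P_1\times\{0,1,2\}$.
Therefore
\begin{equation}\label{inC}
r_k^F\in C\iff F\in P.
\end{equation}
A comparison with the four generators of $A$ shows that
\begin{equation}\label{inA}
\alpha^F\in A\iff F\subset\{1\},\qquad
\beta^F\in A\iff F\subset\{6\}.
\end{equation}
For $k=2,3,4$ the point $r_k^F$ never lies in $A$, because its second
and fifth coordinates are both nonzero. Note also that no point of $B$
has a coordinate equal to $2$.

\smallskip
{\sc Step 2}. We determine the complexes $\Delta_r$ that we need. Let
$q,q',q''\in\{\alpha,\beta\}$.

Suppose that $r=(r_k,q',q'',0)$ with $k\in\{2,3,4\}$, and that
$r^F\in D$. The first component of $r^F$ is not in $A$. Hence the
other two are in $B$ and the last coordinate is $0$, which means that
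$F\subset\{1,\dots,7\}$. By \eqref{inC} we get $\Delta_r=P$, a tree.

Suppose that $r=(q,q',q'',0)$. If $r^F\in D$, then $F$ involves
coordinates of at most one of the three components. By \eqref{inC},
the faces of $\Delta_r$ that avoid the vertex $22$ form three disjoint
copies of $P$. By \eqref{inA}, the remaining faces are the vertex $22$
and three edges, which join it to one endpoint of each copy: to the
endpoint $1$ if the component is $\alpha$, and to the endpoint $6$ if
it is $\beta$. Again $\Delta_r$ is a tree.

\smallskip
{\sc Step 3}. Regard $\{\alpha,\beta\}^3$ as the vertex set of a
cube. Consider its edge from $(\alpha,q',q'')$ to $(\beta,q',q'')$,
and write $\bar r_k=(r_k,q',q'',0)$. By Step~2, the seven pairs
$$
(\bar r_1,\{22,1\}),\quad(\bar r_1,\{1,2\}),\quad(\bar r_2,\{2,3\}),
\quad\dots,\quad(\bar r_5,\{5,6\}),\quad(\bar r_5,\{6,22\})
$$
are bars. By \eqref{glue}, the second end of each bar in this list is
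the first end of the next. Hence, apart from $(\alpha,q',q'',2)$ and
$(\beta,q',q'',2)$, these bars have only six ends.

Since $D$ is symmetric in the three components, we can do the same for
all $12$ edges of the cube. This gives $12\cdot7=84$ bars with at most
$8+12\cdot6=80$ ends. Each bar can be recovered from its top. Namely,
the positions of the two coordinates equal to $2$ determine the
component that varies and the place of the bar in the list, and the
other two components determine the edge of the cube.
\end{proof}

\begin{theorem}\label{notiling}
If $g$ is a nonnegative linear combination of indicator functions of
$2$-tiles contained in $D$, then $\max|g-\one_D|>10^{-3}$.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{count} to the bars of Lemma~\ref{bars}. Then
$W(g)\ge0$ and $W(\one_D)\le-4$, so that
$$
4\le W(g-\one_D)\le47\cdot84\cdot\max|g-\one_D|,
$$
and $47\cdot84=3948<4000$.
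\end{proof}

\begin{remark}
Two ideas of \cite{DGKM} enter the construction. The relative complex
of \cite[Remark~3.6]{DGKM} is the polarization of the module
$$
(x^2,xy,y^2,xu,yv,uv)/(uv,uy^2,vx^2),
$$
which is supported on a chain of three coordinate planes. This module
was our model for $C\setminus A$. The longer path and the seventh
coordinate serve to make the set admissible while the complexes at the
points $r_k$ remain trees. Letting several copies of $C\setminus A$
compete for the same points is an adaptation of the pigeonhole
argument in \cite[Theorem~3.1]{DGKM}.
\end{remark}

The complement of $D$ behaves quite differently from $D$.

\begin{lemma}\label{complement}
The set $\Omega_{22}\setminus D$ is a disjoint union of lines.
\end{lemma}

\begin{proof}
For $p\in\Omega_6\setminus P_\ell$ let $k$ be the largest index with
$p_k\ge\ell$. The points with a given $k$ are characterized by the
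conditions that $p_k\ge\ell$, that $p_j<\ell$ for all $j>k$, and that
$p_j\ge\ell$ for some $j<k-1$. They form a cylinder in direction
$k-1$. Hence $\Omega_6\setminus P_\ell$ is a disjoint union of lines,
and so is
$$
\Omega_7\setminus C=\bigl((\Omega_6\setminus P_2)\times\{0\}\bigr)
\cup\bigl((\Omega_6\setminus P_1)\times\{1,2\}\bigr).
$$

Next, cut $\Omega_7$ into slices by fixing $(p_2,p_3,p_4,p_5)$. If
these coordinates are all zero, the slice meets $A$ in a cylinder in
direction $7$. Otherwise it meets $A$ in the empty set or in a single
line, of direction $1$ or $6$. In each case the rest of the slice is a
cylinder. Thus $\Omega_7\setminus A$ is a disjoint union of lines as
well.

A point outside $D$ has at least one component outside $B$. The points
with at least two such components lie outside $D$ and form a cylinder
in direction $22$. The remaining points outside $D$ form the disjoint
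sets
$$
(\Omega_7\setminus C)\times B\times B\times\{0\},\qquad
(\Omega_7\setminus A)\times B\times B\times\{1,2\},
$$
and those obtained from them by permuting the components.
\end{proof}

\section{A comparison of depth and Stanley depth}\label{Compare}

We now apply the results of Section~\ref{Blocks} with
\begin{equation}\label{param}
m=22,\qquad N=10^6,\qquad L=Nd.
\end{equation}
With this choice the error $6m/N$ in Proposition~\ref{approx} is
smaller than the bound $10^{-3}$ in Theorem~\ref{notiling}. The order
ideal $D$ will give us residue class rings, and its reflection will
give us ideals.

\subsection{The case of residue class rings}

\begin{theorem}\label{main}
Let $d\ge1$, and let $R$ be the polynomial ring in $n=22d$
indeterminates over $K$. There is a monomial ideal $I\subset R$, with
generators independent of $K$, such that $R/I$ is Cohen--Macaulay of
dimension $d$ and
$$
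\Stdepth R/I=\Hdepth_nR/I=\Hdepth_{22}R/I=1.
$$
\end{theorem}

\begin{proof}
{\sc Step 1}. Let $I'=M(\Omega_{22}\setminus D)$, so that
$R/I'=M(D)\ne0$. Then
\begin{equation}\label{basic}
\depth R/I'\ge d\qquad\text{and}\qquad\Hdepth_{22}R/I'\le1.
\end{equation}
The first inequality follows from Lemma~\ref{Dadm} and
Proposition~\ref{deep}. If the second were false, then
Proposition~\ref{approx} with $s=2$ would contradict
Theorem~\ref{notiling}.

\smallskip
{\sc Step 2}. To obtain a Cohen--Macaulay ring we pass to a skeleton
in the sense of Herzog, Soleyman Jahan and Zheng \cite{HSZ}. We repeat
their argument, since we need it for Hilbert depth.

Choose an integer $c\ge1$ that bounds all exponents in the minimal
generators of $I'$. For a monomial $\mu$ let $Z(\mu)$ be the set of
indeterminates whose exponent in $\mu$ is at least $c$, and let $I_j$
be generated by $I'$ and all $\mu$ with $|Z(\mu)|>j$. Then
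$$
I'=I_n\subset I_{n-1}\subset\dots\subset I_d\ne R,
$$
and we set $I=I_d$. The $c$-th power of any product of $d+1$ distinct
indeterminates lies in $I$, so $\dim R/I\le d$.

The module $I_{j-1}/I_j$ is the direct sum, over the sets $Z$ of $j$
indeterminates, of the submodules spanned by the monomials
$\mu\notin I'$ with $Z(\mu)=Z$. Membership in $I'$ is not affected by
raising an exponent that is already at least $c$. Hence the summand
for $Z$ is free over $K[Z]$, and a finite basis is given by those of
its monomials in which all indeterminates of $Z$ have exponent $c$. It
follows that $I_{j-1}/I_j$ has depth at least $j$, and that it has a
Stanley decomposition all of whose summands have dimension $j$.

The exact sequences
$$
0\to I_{j-1}/I_j\to R/I_j\to R/I_{j-1}\to0,\qquad d<j\le n,
$$
give $\depth R/I_{j-1}\ge\min(\depth R/I_j,\ j-1)$. By \eqref{basic}
and descending induction we get $\depth R/I\ge d$. Thus $R/I$ is
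Cohen--Macaulay of dimension $d$. The same sequences show that
$$
\Hdepth_{22}R/I'\ge\min(\Hdepth_{22}R/I,\ d+1),
$$
and so $\Hdepth_{22}R/I\le1$ by \eqref{basic}. Since
$\Stdepth R/I\ge1$ by Proposition~\ref{known}(1), the inequalities
\eqref{chain} complete the proof.
\end{proof}

We can now say exactly how depth and Stanley depth of a residue class
ring constrain each other.

\begin{corollary}\label{pairs}
Let $a,b\in\NN$. There is a proper monomial ideal $I$ in some
polynomial ring $R$ over $K$ with
$$
\depth R/I=a\qquad\text{and}\qquad\Stdepth R/I=b
$$
if and only if $a$ and $b$ are both zero or both positive. For
$a\ge b\ge1$ the ring $R/I$ can be chosen Cohen--Macaulay.
\end{corollary}

\begin{proof}
The condition is necessary by Proposition~\ref{known}(1) and (2), and
the pair $(0,0)$ is realized by $R/I=K$. For $a\ge b\ge1$, take the
ring of Theorem~\ref{main} with $d=a-b+1$, adjoin $b-1$
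indeterminates, and use Proposition~\ref{known}(3).

For $b>a\ge1$ we use the well-known example of two disjoint simplices.
Let $s=b-a+1$, and let
\begin{equation}\label{twosimplices}
I=(X_1,\dots,X_s)(Y_1,\dots,Y_{2s})\subset R=K[X,Y].
\end{equation}
Then $\depth R/I=1$, because the simplicial complex is disconnected.
The decomposition $R/I=K[X]\oplus(Y_1,\dots,Y_{2s})K[Y]$ and
Proposition~\ref{known}(4) give $\Stdepth R/I\ge s$. Equality holds,
since the summand of a Stanley decomposition that contains $X_1$
cannot involve any $Y_j$. It remains to adjoin $a-1$ indeterminates.
\end{proof}

\begin{remarks}
(1) In the standard $\ZZ$-grading, Hilbert depth is the largest depth
of a module with the given Hilbert function; see
\cite[Section~2]{BKU}. Theorem~\ref{main} shows that, already for a
standard grading by the fixed group $\ZZ^{22}$, the first number can
be $1$ while the second is arbitrarily large.

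(2) The proof of Proposition~\ref{approx} works without change if the
summands \eqref{term} carry nonnegative real coefficients. Therefore
the obstruction is not one of integrality, and every direct sum of
copies of the ring in Theorem~\ref{main} has Stanley depth $1$ as
well.

(3) We have used the now customary definition of Stanley depth. The
conjecture in \cite{S} also has a version that admits subalgebras with
generators of higher degree, and our results do not concern that
version. Note also that our ideals are far from squarefree, since the
large offset $L$ is essential for the method.
\end{remarks}

\subsection{The case of ideals}

An ideal contains orthants in all directions, and the Euler
characteristic argument of Section~\ref{Example} is not available for
it. However, admissibility and tilings by lines are both invariant
under reflection, and this is enough for a bound that does not depend
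on $d$.

\begin{theorem}\label{ideal}
Let $d\ge1$, and let $R$ be the polynomial ring in $22d$
indeterminates over $K$. There is a nonzero proper monomial ideal
$J\subset R$, with generators independent of $K$, such that
$$
\depth J-1=\depth R/J\ge d\qquad\text{and}\qquad\Stdepth R/J\ge d,
$$
whereas
$$
\Stdepth J\le\Hdepth_{22}J\le22.
$$
\end{theorem}

\begin{proof}
The reflection $D^*$ of $D$ is a nonempty proper filter. Let
$J=M(D^*)$, with the parameters \eqref{param}. Since $D^*$ and
$\Omega_{22}$ are admissible, so is $\Omega_{22}\setminus D^*$.
Proposition~\ref{deep} gives $\depth R/J\ge d$, and
$\depth J=\depth R/J+1$ because $J$ is the first syzygy module of the
nonfree module $R/J$.

By Lemma~\ref{complement}, the set $\Omega_{22}\setminus D^*$ is a
disjoint union of lines. A line $Q$ in direction $i$ is convex, and
$M(Q)$ has the form $M'\otimes_KK[X_{i1},\dots,X_{id}]$. Any Stanley
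decomposition of $M'$ therefore yields one of $M(Q)$ of depth at least
$d$. The summands of these decompositions are spanned by monomials,
and together they contain each monomial outside $J$ exactly once. Thus
$\Stdepth R/J\ge d$.

Suppose that $\Hdepth_{22}J\ge23$. The only $23$-tiles in
$\Omega_{22}$ are the lines. By Proposition~\ref{approx} there is a
nonnegative combination $g$ of indicator functions of lines contained
in $D^*$ such that $\max|g-\one_{D^*}|<10^{-3}$. The reflection of a
line is a line, and so the function $p\mapsto g(p^*)$ contradicts
Theorem~\ref{notiling}.
\end{proof}

\begin{corollary}\label{three}
For each of the three invariants
$$
\depth R/I,\qquad\Stdepth R/I,\qquad\Stdepth I
$$
there is a sequence of monomial ideals along which it stays bounded,
while the other two tend to infinity.
\end{corollary}

\begin{proof}
For the first invariant take the ideals \eqref{twosimplices}. They are
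tensor products of two maximal ideals, so $\Stdepth I\ge s$ by
Proposition~\ref{known}(4). For the second take the ideals $I'$ in
\eqref{basic}. Here $\Stdepth I'\ge d$ follows from
Lemma~\ref{complement}, as in the preceding proof. For the third use
Theorem~\ref{ideal}.
\end{proof}

\begin{remark}
We do not claim that the constant $22$ in Theorem~\ref{ideal} is
optimal, but it cannot be lowered to $1$. If $\depth J\ge2$ and $X$ is
an indeterminate, then $J/XJ$ has positive depth. Since
$\Stdepth J\ge\Stdepth J/XJ+1$ by \cite[Proposition~2.11]{BKU}, the
implication \eqref{first} gives $\Stdepth J\ge2$. So the least Stanley
depth attained by monomial ideals of arbitrarily large depth lies
between $2$ and $22$. We have not determined its exact value.
\end{remark}

\end{document}
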